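\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\SL}{\widetilde{\mathrm{SL}}(2,\R)}
\newcommand{\EE}{\widetilde{\mathrm E}(2)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{Int}

\title{Compact embedded surfaces of large constant mean curvature in homogeneous three-manifolds}
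\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a homogeneous three-manifold diffeomorphic to $\R^3$ that is not isometric to $\SL$ or $\EE$ with a left invariant metric. We prove that every compact embedded surface in $X$ of sufficiently large constant mean curvature is a sphere. Nothing is assumed about its area, genus, symmetry or stability. In the two remaining families of spaces we obtain the same conclusion under an arbitrary bound on the diameter. The proof replaces Alexandrov reflection by an integral formula for the chords that a domain cuts on the orbits of a Killing field.
\end{abstract}

\section{Introduction.}

In what follows, {\bf $X$ is a homogeneous three-manifold diffeomorphic to $\R^3$}, and surfaces are connected. Meeks, Mira, P\'erez and Ros \cite{mmpr} conjectured that the isoperimetric domains of $X$ are topological balls. They later proved that two spheres in $X$ with the same constant mean curvature are congruent \cite{mmpr2}. So the classification of compact embedded surfaces of constant mean curvature, isoperimetric or not, reduces to a question about the genus.

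\begin{conjecture}[Alexandrov problem; see \cite{fm,mp}]\label{conj}
Every compact embedded surface of constant mean curvature in $X$ is a sphere.
\end{conjecture}

Alexandrov's reflection method \cite{al} proves this when $X$ has enough planes of symmetry. This is the case for $\R^3$, $\mathbb H^3$, $\mathbb H^2\times\R$ \cite{hh}, the standard $\mathrm{Sol}_3$ \cite{dm}, and the other semidirect products $\R^2\rtimes_A\R$ with $A$ diagonal. Most homogeneous metrics admit no reflection at all. We prove the following.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(1)] Suppose that $X$ is not isometric to $\SL$ or $\EE$ with a left invariant metric. There is $H_0=H_0(X)$ such that every compact embedded surface in $X$ with constant mean curvature $H\geq H_0$ is a sphere.
\item[(2)] For every $X$ and every $R>0$ there is $H_0=H_0(X,R)$ such that the same holds for surfaces of extrinsic diameter at most $R$.
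\end{enumerate}
In both cases, by \cite{mmpr2}, the surface is determined by $H$ up to congruence.
\end{theorem}

Item (1) covers all left invariant metrics on $\mathrm{Sol}_3$, on $\mathrm{Nil}_3$, and on the non-unimodular groups $\R^2\rtimes_A\R$ with $\det A\neq0$. The constant $H_0$ comes from compactness and is not explicit. We do not prove Conjecture~\ref{conj} for the other values of $H$, nor the isoperimetric conjecture of \cite{mmpr}. The latter was recently settled in $\mathrm{Nil}_3$ by Espinar and Mira \cite{em}, using stability.

Theorem~\ref{main} does not follow from the Euclidean theorem by rescaling. Rescaled surfaces may converge to non-compact surfaces, or to unions of tangent spheres as in \cite{cm}, and in other spaces the conclusion is false. Mazzeo and Pacard \cite{mz} constructed tubes of large constant mean curvature around closed geodesics. Liu and Ma \cite{lm} found embedded tori of every large constant mean curvature in hemispheres of certain Berger spheres.

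The paper is organized as follows. Section~\ref{s2} gives a Minkowski formula, saying that a certain signed measure on the enclosed domain has total mass zero. Section~\ref{s3} shows that this measure is positive, up to a divergence and a small error. Pairing the two ends of a chord is the idea behind the Euclidean symmetry proofs by Steiner symmetrization in \cite{lyy,gh}. Here it is applied to Killing fields whose orthogonal planes need not be integrable. Section~\ref{s4} shows that, where the positive measure is small, the domain resembles a union of balls and solid Delaunay surfaces. In such regions no absolute error is affordable, since they may be arbitrarily large. Sections~\ref{s5} and \ref{s6} treat them by cutting the small necks and using the fluxes of Korevaar, Kusner and Solomon \cite{kks}. Section~\ref{s7} combines the two estimates.

\section{Background material.}\label{s2}

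Let $\Sigma\subset X$ be a compact embedded surface of constant mean curvature $H$. It is real analytic and bounds a compact domain $\Omega$. Unit normals $\nu$ point outwards, and round balls have positive mean curvature. For a vector field $Z$ we write $S=\sym\nabla Z$.

\subsection{The ambient manifolds.}

The following facts can be found in \cite{mp}. The space $X$ is a Lie group with a left invariant metric, so right invariant vector fields are Killing. Their flows are free and proper, since $X$ has no non-trivial compact subgroup. Either $X$ is $\SL$, or it is
\[
\R^2\rtimes_A\R=\big(\{(p,t)\in\R^2\times\R\},\ |e^{-tA}dp|^2+dt^2\big).
\]
In the second case the right invariant fields are spanned by the horizontal fields $\partial_1,\partial_2$ and by $K^v=\partial_t+Ap\cdot\partial_p$, and $\sigma(p,t)=(-p,t)$ is an isometry.

If $A$ has an eigenvalue on the imaginary axis, then $X$ is isometric to $\R^3$, to a product $\mathbb H^2(\kappa)\times\R$, or to one of $\mathrm{Nil}_3$, $\EE$, $\SL$ with a left invariant metric. Reflection settles the first two spaces. By Lemma~\ref{exp} below, it remains to treat two cases.

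\medskip\noindent{\bf Case (A).} There are a vector field $Z$ and constants $c,C>0$, independent of $\Sigma$, with the following property. For each $x\in\Omega$ we have $S(x)\ge c$, and $Z$ differs by a right invariant field from a field $Z_x$ with $Z_x(x)=0$ and $|\nabla Z_x|+|\nabla^2Z_x|\le C$ on $B(x,1)$.

\medskip\noindent{\bf Case (B).} $X=\R^2\rtimes_A\R$, where $A$ has no eigenvalue on the imaginary axis. We take $Z=p\cdot\partial_p$, so that $S$ is the orthogonal projection onto the horizontal planes. For $c\in\R^2$ we put $Z_c=(p-c)\cdot\partial_p$.

\begin{lemma}\label{exp}
Case (A) holds in $\mathrm{Nil}_3$. After a left translation of $\Sigma$, it also holds in any $X$ for surfaces of diameter at most $R$.
\end{lemma}

\begin{proof}
In $\mathrm{Nil}_3$ let $Z$ generate the Heisenberg dilations, as in \cite{em}. Then $S$ has eigenvalues $1,1,2$. Since the dilations are automorphisms, $Z$ differs from each of its left translates by a right invariant field.

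For the second claim it suffices to make $S$ positive definite on a given compact set. The group $X$ has a closed two-dimensional subgroup $P$, isomorphic to $\R^2$ or to the affine group $\{(u,v):v>0\}$. The normal geodesics of $P$ identify $X$ with $(P\times\R,g_t+dt^2)$, where each $g_t$ is left invariant.

If $P=\R^2$, put $Z_0=p\cdot\partial_p$. Otherwise $v^2g_t$ has constant coefficients in $du,dv$, and we put $Z_0=-\partial_v$. Then $\sym\nabla Z_0$ equals $g_t$ or $g_t/v$, respectively. So $Z=Z_0+\ve t\partial_t$ works for small $\ve>0$.
\end{proof}

\subsection{Rescaling and the Minkowski formula.}

The first variation formula gives $\int_\Sigma(\tr S-\la S\nu,\nu\ra)=2H\int_\Omega\tr S$. In both cases the first integrand has a positive lower bound, so $H>0$.

Multiply the metric by $H^2$ and put $\de=1/H$. {\bf From now on $\Sigma$ has mean curvature $1$, and $\de$ is small.} The {\it chart at $x$} is the left translate by $x$ of rescaled normal coordinates at the identity. In Case (B) we use instead the coordinates $(p,t)$, with $A$ replaced by $\de A$. As $\de\to0$, the metric converges smoothly in these charts to the Euclidean one, and right invariant fields of unit length at the origin subconverge to constant fields. Also $|\nabla S|=O(\de)$.

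For a compact domain $D$ and a field of endomorphisms $B$, put
\[
\cT_D(B)=\int_{\partial D}(\tr B-\la B\nu,\nu\ra)-2\int_D\tr B .
\]
If $\partial D$ is $C^{1,1}$ with mean curvature $H_D$, then for every vector field $Y$,
\begin{equation}\label{fv}
\cT_D(\nabla Y)=\int_{\partial D}2(H_D-1)\la Y,\nu\ra .
\end{equation}
The left side vanishes when $Y$ is Killing. Define a signed measure $\cV$ on $\Omega$ by $\int\chi\,d\cV=\cT_\Omega(\chi S)$. The Minkowski formula reads
\begin{equation}\label{mink}
\cV(\Omega)=0 .
\end{equation}

\section{Chords along Killing orbits.}\label{s3}

Let $K\neq0$ be right invariant and $e=K/|K|$. A {\it chord} is a component of the intersection of $\Int\Omega$ with an orbit of $K$. We measure families of chords with the area element $dy$ of the orbit space.

Transport the normals at the forward and backward ends of a chord along it by the flow of $K$. This defines unit fields $N_\pm$ on $\Int\Omega$. Let $\xi_\pm$ be their components orthogonal to $K$.

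\begin{lemma}\label{chord}
There are a finite measure $\cD_K\ge0$ on $\Omega$ and a field $V_K=\xi_++\xi_-+\theta e$, with $|\theta|\le1$, such that for every Lipschitz function $w$,
\begin{equation}\label{ch}
2\,\cT_\Omega(w\,e\otimes e)=\int w\,d\cD_K+\int_\Omega\la\nabla w,V_K\ra .
\end{equation}
Moreover:
\begin{enumerate}
\item[(1)] In $\Int\Omega$, $\dv N_\pm=\dv\xi_\pm=2+\lambda_\pm$, where $0\le\lambda_\pm\le\cD_K$.
\item[(2)] The integral of $|\xi_+-\xi_-|^2\,dy$ over a family of chords is at most the $\cD_K$-measure of the set of their ends.
\end{enumerate}
\end{lemma}

\begin{proof}
By analyticity, the orbits tangent to $\Sigma$ project to finitely many points and arcs. We call the surfaces over these arcs {\it walls}. After discarding finitely many orbits, the orders of tangency are constant along each wall. Then $N_\pm$ has continuous limits on both sides of each wall. The discarded orbits have zero area, so they do not affect the divergence theorem for bounded fields.

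Off the walls, $N_+$ is the unit normal of a local foliation by translates of $\Sigma$, so $\dv N_+=2$. The field $N_+-\xi_+$ is a flow invariant multiple of $K$ and is divergence free.

Let $\mathbf n$ be a unit normal of a wall. If the forward end of the chord is continuous across the wall, so is $N_+$. Otherwise the chords on one side, say the side of $\mathbf n$, are stopped near a fold of $\Sigma$, where $\nu=\mathbf n$. On that side $\la N_+,\mathbf n\ra=1$, so the jump of $\la N_+,\mathbf n\ra$ is non-negative. The same holds for $N_-$. These jumps define $\lambda_\pm\geq0$.

Let $w_\pm$ be the values of $w$ at the ends of a chord, and put
\[
\kappa_\pm=\sqrt{1-|\xi_\pm|^2},\qquad q_\pm=\la\xi_\pm,\xi_\pm-\xi_\mp\ra/\kappa_\pm .
\]
At the ends, $dA=dy/\kappa_\pm$. The divergence theorem for $w(\xi_++\xi_-)$ therefore gives
\[
2\int_\Sigma w\,(1-\la\nu,e\ra^2)-\int(w_+q_++w_-q_-)\,dy
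=\int_\Omega\big(4w+\la\nabla w,\xi_++\xi_-\ra\big)+\int w\,d(\lambda_++\lambda_-).
\]

We have $q_\pm\ge-|\xi_\pm|(1-|\xi_\pm|)/\kappa_\pm\ge-1$. The differential of $\xi\mapsto\xi/\sqrt{1-|\xi|^2}$ is at least the identity, so
\[
q:=q_++q_-\ge|\xi_+-\xi_-|^2 .
\]
Let $\tilde q_+$ be the point of $[0,q]$ nearest to $q_+$. Put $\tilde q_-=q-\tilde q_+$ and $\theta=q_+-\tilde q_+$. Then $|\theta|\le1$ and
\[
w_+q_++w_-q_-=w_+\tilde q_++w_-\tilde q_-+\theta\int_{\rm chord}\la\nabla w,e\ra\,ds .
\]
Let $\cD_K$ be the sum of $\lambda_++\lambda_-$ and of the measures $\tilde q_\pm\,dy$, placed at the corresponding ends. All the claims follow.
\end{proof}

Let $\mathfrak k$ be the space of all right invariant fields in Case (A), and of the horizontal ones in Case (B). Evaluation at $x$ identifies $\mathfrak k$ with the range of $S(x)$. Let $g_x(K)\,dK$ be the centered Gaussian measure on $\mathfrak k$ for which $K(x)$ has covariance $S(x)$, and put $w_K(x)=|K(x)|^2g_x(K)$. Then
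\[
S=\int w_K\,e\otimes e\,dK,\qquad\int w_K\,dK=\tr S,\qquad\int|\nabla w_K|\,dK=O(\de).
\]
The last bound holds because $|\nabla S|=O(\de)$ and $|\nabla K|\le C\de|K|$.

Define the {\it defect} $\cD=\frac12\int w_K\cD_K\,dK$ and the bounded field $V=\frac12\int w_KV_K\,dK$. Applying \eqref{ch} to $\chi w_K$ and integrating in $K$, we obtain, for Lipschitz $\chi\ge0$,
\begin{equation}\label{id}
\int\chi\,d\cV=\int\chi\,d\cD+\int_\Omega\la\nabla\chi,V\ra+O(\de)\int_\Omega\chi .
\end{equation}

\section{Regions of small defect.}\label{s4}

\begin{definition}
A {\it solid} in $\R^3$ is an open unit ball or, in Case (B) only, the open region enclosed by an unduloid with mean curvature $1$ and vertical axis. Cylinders count as unduloids. A {\it model} is a union of disjoint solids. Its {\it contact set} consists of the points that lie on the boundaries of two of them.
\end{definition}

Write a solid as $\{|p-p_0|<r(t)\}$, and let $\rho=(1+r'^2)^{-1/2}$ be the length of the horizontal part of $\nu$. Delaunay's first integral says that $r\rho-r^2$ is constant. It is zero for a ball and positive for an unduloid, so $\rho\ge r$.

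A {\it core point} is a point of the axis where $r$ is maximal. The ball of radius $1/2$ about it lies in the solid. Consecutive core points of an unduloid are at most $\pi$ apart. In particular, models are locally finite.

\begin{lemma}\label{contact}
The contact set of a model consists of isolated points and vertical lines. There is an absolute constant $c_0\in(0,1/4)$ such that, at any contact involving an unduloid, both solids have radius at least $c_0$.
\end{lemma}

\begin{proof}
At a contact, $r_1+r_2$ is the distance $d$ between the axes, and $\rho_1=\rho_2$. If these analytic relations hold on an interval, the first integrals force $r_1$ and $r_2$ to be constant.

If one solid is an unduloid, its axis misses the other solid, so $d\ge1/2$. Suppose that $r_1\to0$ along a sequence of such contacts. In the limit, the first solid contains a unit ball with a pole at the contact point. The second is smooth there, with $\rho_2\ge r_2\ge1/2$. So the two solids overlap, which is impossible.
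\end{proof}

\begin{proposition}\label{rig}
Suppose that $\de_j\to0$, $L_j\to\infty$, $x_j\in\Omega_j$ and $\cD(B(x_j,L_j))\to0$. In the charts at $x_j$, a subsequence of the $\Omega_j$ converges to a model $U$. The surfaces $\Sigma_j$ converge to $\partial U$ with multiplicity one, as varifolds and locally in Hausdorff distance. The convergence is smooth away from the contact set.
\end{proposition}

\begin{proof}
{\bf Step 1: the limit.} By \eqref{id}, the areas are locally bounded. By Allard's compactness theorem and the monotonicity formula \cite{all}, a subsequence converges to an integral varifold, and in the Hausdorff sense to its support $M$. Let $U$ be the union of the components of $\R^3-M$ whose compact subsets eventually lie in $\Omega_j$. We may assume that $\Omega_j\to U$ in $L^1_{\rm loc}$. Formula \eqref{id}, with $\chi$ supported outside $\overline U$, shows that $M\subset\overline U$.

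Comparison with $\Sigma_j$ gives the following property.
\begin{quote}
$(*)$ If a smooth domain contained in $U$ has a boundary point on $M$, its mean curvature there is at least $1$.
\end{quote}

We draw two consequences. First, $\Int\overline U=U$. Indeed, the limit varifold is stationary in $\Int\overline U$. If $M$ met this set, it would have a regular point there \cite{all}, contradicting $(*)$.

Second, $U$ contains no closed flat disk of radius $3$. Otherwise $(*)$, applied to the spherical caps spanning its boundary, would put a closed ball of radius $3$ in $U$, and hence in $\Omega_j$. Sliding this ball until it touches $\Sigma_j$ gives a contradiction.

Fix a ball $B$ and consider the directions $e$ with $B+\R_+e\subset U$. They meet each great circle in a null set. For at a density point, these half-infinite tubes would cover a distant disk of radius $3$.

After passing to a subsequence, Fubini's theorem now shows that almost every direction $e$ of $\mathfrak k$ has two properties. The measures $\cD_K$ tend locally to zero for the fields $K$ with $K(x_j)=e$, and $U$ contains no half-infinite open tube in the directions $\pm e$. Fix such an $e$.

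\medskip\noindent{\bf Step 2: the ends of the chords are smooth.} Take a small closed disk $\Delta\subset U$ orthogonal to $e$. Use flow coordinates $(y,s)\in\Delta\times\R$. Let $h_j(y)$ be the forward end of the chord through $y$, and $G_j=\{s<h_j(y)\}$.

Extend $N_+$ and $\lambda_+$ from a neighborhood of $\Delta$ to the whole cylinder by flow invariance, and call the results $N_j$ and $\lambda_j$. Then $\lambda_j\to0$ locally. On the graph of $h_j$ we have $N_j=\nu$. On the parts of $\partial G_j$ contained in walls, the inner limit of $1-\la N_j,\nu\ra$ is the density of $\lambda_j$. So for compactly supported $w\geq0$,
\[
\int_{\partial G_j}w\le\int_{G_j}\big(2w+\la\nabla w,N_j\ra\big)+\int w\,d\lambda_j .
\]

A subsequential limit $G=\{s<h_+(y)\}$, with $h_+\le\infty$, thus satisfies $\int_{\partial G}w\le\int_G\dv(wN)$. Here $N$ is a weak limit of the $N_j$, with $|N|\le1$ and $\dv N=2$. In other words, $N$ calibrates $G$. Hence $G$ locally minimizes $\Area-2\Vol$, its boundary is smooth with mean curvature $1$, and $N=\nu$ on it. We refer to \cite{gi} for the regularity, density and compactness properties of minimizers. Also, the part of $\Int G$ where $s>0$ lies in $\Int\overline U=U$.

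The Jacobi function $\la\nu,e\ra\ge0$ is positive. Otherwise $\partial G$ would contain a whole line parallel to $e$, while $G\supset\{s\le0\}$. If $h_+$ were not locally bounded, the translates $G-se$ would converge, as $s\to\infty$, to a minimizer with non-empty interior. This would give a half-infinite tube in $U$. So $h_+$ is finite and smooth. Since $h_j\to h_+$ in measure, its graph lies in $M$. The same applies to the backward ends $h_-$.

\medskip\noindent{\bf Step 3: symmetry.} By Lemma~\ref{chord}(2), $\xi_+=\xi_-$ in the limit. This means that $h_++h_-$ is constant on $\Delta$. So each component $U_0$ of $U$ is symmetric about a plane orthogonal to $e$, and meets the lines parallel to $e$ in bounded intervals centered on that plane.

In Case (B), two such reflections generate an irrational rotation. It follows that $U_0=\{|p-p_0|<r(t),\ t\in I\}$ for an open interval $I$. By Step 2, $r$ is a smooth solution of Delaunay's equation. It cannot have a positive limit at a finite end of $I$, because the resulting flat face would contradict $(*)$. So $U_0$ is a solid. In Case (A), this argument applies with almost every direction as the vertical, so $U_0$ is a unit ball.

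Thus $M=\partial U$. The constancy theorem and the first variation formula give multiplicity one off the contact set. Allard's regularity theorem gives the smooth convergence.
\end{proof}

\section{Cutting the small necks.}\label{s5}

Given $L>0$, call $x\in\Omega$ {\it good} if $\cD(B(x,L))\le1/L$, and {\it bad} otherwise. For each good point we choose a model that approximates $\Omega$ in its chart. By Proposition~\ref{rig}, the error tends uniformly to zero as $L\to\infty$ and $\de\to0$.

The symbol $o(1)$ refers to this limit. To prove a uniform statement, it suffices to consider a sequence converging to a fixed model. We describe the constructions below in these terms, and only at distance greater than $L$ from the bad points.

Let $c_1=c/3$ in Case (A) and $c_1=c_0^2/10$ in Case (B). Let $C_0=\sup|V|+\sup\tr S$. Fix $\Lambda\ge10$, independent of $\Sigma$, with
\begin{equation}\label{Lam}
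\frac{C_0}{2(\Lambda-1)}\le\frac{c_1}4 .
\end{equation}
We also require that each point of a solid at distance at least $c_0/8$ from its axis lies in an inscribed ball of radius $4/\Lambda$. This is possible by compactness.

Let $O$ minimize $\Area(\partial O)-2\Lambda\Vol(O)$ among subsets of $\Omega$. By the regularity theory for the obstacle problem \cite{mi,bk}, $\partial O$ is an embedded $C^{1,1}$ surface. Its mean curvature is $\Lambda$ on the {\it free boundary} $\partial O-\Sigma$, and $1$ almost everywhere on $\partial O\cap\Sigma$. Put
\[
d\bar m=2(\Lambda-1)\,dA\quad\text{on the free boundary.}
\]
Where they meet, $\partial O$ and $\Sigma$ are tangent $C^{1,1}$ graphs. So removing from $\Omega$ any union of components of $\Omega-O$ again leaves a $C^{1,1}$ domain.

\begin{lemma}\label{O}
For small $\de$:
\begin{enumerate}
\item[(1)] $O$ contains every geodesic ball of radius $2/\Lambda$ contained in $\Omega$.
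\item[(2)] Around each of its points, $\partial O$ contains a graph of uniform size and uniformly bounded $C^{1,1/2}$ norm.
\end{enumerate}
\end{lemma}

\begin{proof}
On such a ball $B$, let $Y$ be $\Lambda/2$ times the radial position field. Then $|Y|\le1$, $Y=\nu$ on $\partial B$, and $\dv Y<2\Lambda$. Therefore
\[
\Area(\partial(O\cup B))-\Area(\partial O)\le\int_{B-O}\dv Y ,
\]
and minimality gives $\Vol(B-O)=0$.

If (2) fails, rescale at points where the largest radius of a graph of small scale invariant $C^{1,1/2}$ norm is almost minimal. The mean curvatures tend to zero. By $W^{2,p}$ estimates, the limit is a complete non-flat minimal surface in $\R^3$. Two sheets bounding a layer of $O$ cannot collapse, since removing a disk from that layer would lower the functional. So the limit minimizes area among small variations to the side of $O$, and it is two-sided and stable. Such a surface is a plane \cite{fcs}, a contradiction.
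\end{proof}

By item (1) and Proposition~\ref{rig}, each point of $\Omega-O$ lies within $o(1)$ of the contact set, or within $c_0/4$ of the axis of an unduloid and away from its core points.

Outside these axial zones, $\partial O$ consists of disjoint sheets, one for each solid, converging in $C^1$ to its boundary. Indeed, $\partial O=\Sigma$ away from the contact set, and item (2) extends the convergence of these oriented sheets across it. In particular, each ball of the model is the $C^1$ limit of a component of $O$.

In Case (A) we call these components {\it cells}, and put $m=\bar m$. Apply \eqref{fv} to a cell $Q$ with $Y=Z_x$, where $x$ is its approximate center. Since $\la Z_x,\nu\ra=\la S(x)\nu,\nu\ra+o(1)$, we get
\begin{equation}\label{cellA}
\cT_Q(S)\ge c_1\,m(Q).
\end{equation}

\section{Vertical chains.}\label{s6}

In this section we assume Case (B) and prove a substitute for \eqref{cellA}.

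\subsection{Stations and cells.}

Call a component of $\Omega-O$ {\it lateral} if it contains a good point whose distance to the axis of a nearest solid, in the model chosen for that point, is at least $c_0/2$. Call the other components {\it axial}. By Lemma~\ref{contact}, a lateral component lies near contacts where both radii are at least $c_0/2-o(1)$. An axial component lies near the axis of an unduloid, or near a contact of two balls where both radii are at most $c_0/2+o(1)$. Each half of a ball has at most one contact of the last kind.

Let $\widetilde O$ be $\Omega$ minus the lateral components, and let $m$ be the restriction of $\bar m$ to $\partial\widetilde O$.

For each good point, collect the core points of its model within distance $5$ of it. Choose a maximal $1/2$-separated subset of all these points. Through each chosen point passes a component $D_s$ of a horizontal slice of $O$, which is $C^1$-close to a round disk. We call it a {\it station} $s$, and denote its centroid by $x_s$. A ball carries exactly one station, near its equator. Consecutive stations on an unduloid differ in height by a number between $1/3$ and $5$.

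The stations divide $\widetilde O$ into closed {\it cells} of three types:
\begin{enumerate}
\item[(a)] half of a ball, bounded by one station;
\item[(b)] the part of an unduloid between two stations;
\item[(c)] the upper half of a ball and the lower half of another, joined by axial components.
\end{enumerate}
Each station has one cell above it and one below it, so the cells form chains.

For a union of cells, the boundary integral in $\cT$ is taken over $\partial\widetilde O$ only. Let $\zeta$ be the upward conormal of $\partial O$ along $\partial D_s$, and define the flux
\[
\Phi_s(Y)=\int_{\partial D_s}\la\zeta,Y\ra-2\int_{D_s}\la\partial_t,Y\ra .
\]
For a cell $Q$ with lower station $s$ and upper station $s'$, the first variation formula gives
\begin{equation}\label{bal}
\cT_Q(\nabla Y)=\int_Q\la Y,\nu\ra\,dm+\Phi_{s'}(Y)-\Phi_s(Y).
\end{equation}
The term of a missing station is omitted.

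Work in the chart at $x_s$. Let $Y_i$, $i=1,2$, be the infinitesimal rotation in the $(p_i,t)$-plane of geodesic normal coordinates at $x_s$. Then $\sigma_*Y_i=-Y_i$. On bounded sets,
\begin{equation}\label{Y}
\sym\nabla Y_i=O(\de^2),\qquad Y_i=p_i\partial_t-t\partial_i+O(\de),\qquad dt(Y_i)=p_i+O(\de|p|).
\end{equation}
The first two estimates hold with derivatives, and the third follows because $dt(Y_i)$ is odd in $p$.

Define the horizontal force, the tension and the torque of the station by
\[
F_s=(\Phi_s(\partial_i))_{i=1,2},\qquad f_s=\Phi_s(K^v),\qquad\tau_s=(\Phi_s(Y_i))_{i=1,2}.
\]
Put $c_s=\tau_s/f_s$ if $|\tau_s|<\eta f_s$, and $c_s=0$ otherwise. The small constant $\eta>0$ is fixed below. We regard $c_s$ as a vertical line in $X$, and set $\mu_s=\Phi_s(Z_{c_s})$.

\subsection{The estimate for one cell.}

Let $m^*(Q)$ be the $m$-measure of the union of $Q$ and its adjacent cells.

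\begin{lemma}\label{step}
There is an absolute constant $C$ with the following property. If $\eta$ is small, and then $L$ is large and $\de$ is small, every cell satisfies
\[
E_Q:=\cT_Q(S)-\mu_{s'}+\mu_s\ \ge\ 2c_1m(Q)-C\sqrt\eta\,m^*(Q)-\eta\de|F_s| .
\]
\end{lemma}

\begin{proof}
Consider a sequence converging to a model. Let $c$ be within $\eta+o(1)$ of the axis of a solid. On the part of the support of $m$ belonging to that solid,
\begin{equation}\label{lever}
\la Z_c,\nu\ra\ge r\rho-\eta-o(1)\ge c_0^2/4-\eta-o(1)\ge2c_1 .
\end{equation}
With \eqref{bal}, this proves the lemma for type (a).

For the other types we use the chart at $x_s$ and write $x_{s'}=(d,\ell)$. We introduce a flux $\Phi$, a point $z$ and a size $a$.
\begin{itemize}
\item For type (b), let $\Phi=\Phi_s$, $z=x_s$ and $a=1$.
\item For type (c), let $O_1,O_2$ be the lower and upper components of $O$, and let $N$ be the union of the axial components between them. Choose $z\in N$, and put
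\[
\Gamma=\partial N\cap\partial O_1,\qquad\Phi(Y)=\int_\Gamma\la Y,\nu\ra\,d\bar m,\qquad a=\bar m(\Gamma).
\]
\end{itemize}
In both cases put $F=(\Phi(\partial_i))_{i=1,2}$ and $f=\Phi(K^v)$.

For type (c), subtracting \eqref{fv} for $\Omega$ and for $\Omega-N$ gives
\begin{equation}\label{neck}
\cT_\Omega(\nabla Y)-\cT_{\Omega-N}(\nabla Y)=-\int_{\partial N}\la Y,\nu\ra\,d\bar m .
\end{equation}
The left side involves only integrals over $N$ and $\partial N$. For a Killing field it vanishes, so the integrals over the two sides of $N$ cancel. In particular $\bar m(\partial N)=(2+o(1))a$.

For either type, it follows that $F_s=F+O(m(Q))$ and that $f_s$ and $f_{s'}$ equal $f+O(m(Q)+\de|F|)$.

The field $Z_{c_s}-Z_{c_{s'}}$ is the Killing field $(c_{s'}-c_s)\cdot\partial_p$. So \eqref{bal} expresses $E_Q$ as $F\cdot(c_{s'}-c_s)$ plus the integral of $\la Z_c,\nu\ra\,dm$. Here $c=c_{s'}$ for type (b). For type (c), $c=c_s$ on $O_1$ and $c=c_{s'}$ on $O_2$. By \eqref{lever},
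\begin{equation}\label{E}
E_Q\ge2c_1m(Q)+F\cdot(c_{s'}-c_s).
\end{equation}

For type (c) we have $(F,f)=\frac a2\big((d,\ell)+o(1)\big)$ and $c_{s'}-c_s=d+O(\eta)$. So the last term of \eqref{E} is at least $-C\eta a$. This proves the lemma if $m^*(Q)\ge\sqrt\eta\,a$.

From now on we assume, for type (c), that $m^*(Q)<\sqrt\eta\,a$. Then $f_s,f_{s'}\ge a/2$. Applying \eqref{fv} to $O_k$ with $Y=K^v$ bounds the axial force at its other pole, and gives $\bar m(\partial O_k)\le Ca$ for $k=1,2$.

\medskip\noindent{\bf Step 1: the torque is almost conserved.} Let $Y_i'$ be the fields $Y_i$ of the station $s'$. We claim that
\begin{equation}\label{tq}
\tau_{s,i}=\Phi(Y_i)+O(m(Q)+\de^2a),\qquad\tau_{s',i}=\Phi(Y_i')+O(m(Q)+\de^2a).
\end{equation}
For type (b) this follows from \eqref{bal} and \eqref{Y}.

For type (c), first apply \eqref{neck} to the position field centered at $z$. Since $N$ has diameter $o(1)$, we have $\Vol(N)=o(1)\Area(\partial N)$. We obtain $\Area(\partial N)+\Vol(N)\le Ca$. So the left side of \eqref{neck} is $O(\de^2a)$ for $Y=Y'_i$.

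It remains to prove $\cT_{O_1^+}(\nabla Y_i)=O(\de^2a)$ for the upper half $O_1^+$ of $O_1$. The lower half of $O_2$ is treated in the same way, and \eqref{tq} then follows from the first variation formula on these halves.

Write $\partial O_1$ as the radial graph of a function $u$ on the unit sphere. Then $u\to1$ in $C^1$. Let $v=u-u\circ\sigma$. Since $\sigma$ is an isometry, $v$ solves a linear equation in divergence form. Its coefficients converge uniformly to those of $\Delta+2$, and its right side has $L^1$ norm at most $Ca$.

Let $v_1$ be the projection of $v$ to the first spherical harmonics. As $L^1\subset W^{-1,3/2}$ in dimension two,
\[
\|v-v_1\|_{W^{1,3/2}}\le Ca+o(1)\|v\|_{W^{1,3/2}} .
\]
Because $v\circ\sigma=-v$, the function $v_1$ is a combination of $p_1$ and $p_2$. Because $x_s$ is the centroid of $D_s$, the integrals of $(u^3-u^3\circ\sigma)p_i$ over the equator vanish. By the trace theorem, $v_1$ then satisfies the same bound as $v-v_1$. Hence $\|v\|_{W^{1,3/2}}\le Ca$. Finally, $\sigma_*Y_i=-Y_i$ and \eqref{Y} give
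\[
2\,|\cT_{O_1^+}(\nabla Y_i)|=|\cT_{O_1^+}(\nabla Y_i)-\cT_{\sigma O_1^+}(\nabla Y_i)|\le C\de^2\|v\|_{W^{1,1}}\le C\de^2a .
\]

\medskip\noindent{\bf Step 2: reduction to an almost vertical cell.} For type (c), the field $Y_i$ is almost tangent to $\partial O_1$. So
\[
\tau_{s,i}=\int_{O_1^+}\la Y_i,\nu\ra\,d\bar m+O(\de^2a)=o(a),
\]
and likewise $\tau_{s'}=o(a)$. For type (b), the torques, $F$ and $d$ tend to zero by rotational symmetry, while $f\to2\pi(r\rho-r^2)>0$.

For both types, then, $c_s$ and $c_{s'}$ are given by the quotients of torque and tension, and $c_{s'}-c_s=d+o(1)$. If $d$ has a non-zero limit, the cell has type (c), the last term of \eqref{E} is positive, and we are done. So we may assume that $d\to0$, that $z$ approaches the axis, that $F=o(f)$, and that $a=O(f)$.

\medskip\noindent{\bf Step 3: the lines $c_s$ follow the force.} Let $K$ be the right invariant field equal to $Y_i-Y_i'$ at $z$. By \eqref{Y},
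\[
K=(d_i+o(\de))K^v-\ell\,\partial_i+O(\de)\partial_1+O(\de)\partial_2 .
\]
The field $J=(Y_i-Y_i'-K)/\de$ is bounded in $C^2$, vanishes at $z$, and has $\sym\nabla J=O(\de)$.

We claim that $\Phi(J)=o(a)$. For type (c) this holds because $\Gamma$ shrinks to $z$. For type (b), $J$ subconverges to an infinitesimal rotation about a point of the axis, whose flux through a parallel of an unduloid is zero.

Now \eqref{tq} gives
\[
\tau_s-\tau_{s'}=fd-\ell F+O(\de|F|+m(Q))+o(\de)f .
\]
In our chart, $c_{s'}-c_s=d+e^{\de\ell A}\tau_{s'}/f_{s'}-\tau_s/f_s$, and both quotients are $o(1)$. Therefore
\[
c_{s'}-c_s=\frac{\ell F}f+O\Big(\frac{\de|F|+m(Q)}f\Big)+o(\de).
\]
Since $\ell\ge1/3$ and $F=o(f)$, we conclude that
\[
F\cdot(c_{s'}-c_s)\ge-o(1)\,m(Q)-o(\de)|F| .
\]
Together with \eqref{E}, this proves the lemma.
\end{proof}

\subsection{Summing along a chain.}

An {\it end} of a union of cells $W$ is a station with exactly one adjacent cell in $W$. It carries the sign $+$ if this cell is below it, and $-$ otherwise. Let $m_s$ be the $m$-measure of the two cells adjacent to $s$.

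\begin{proposition}\label{chain}
We can fix $\eta$ so that, for large $L$ and small $\de$, every union of cells $W$ satisfies
\begin{equation}\label{cellB}
\cT_W(S)\ge c_1m(W)+\sum_{\rm ends}\big(\pm\mu_s-|F_s|-m_s\big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{bal}, $F_{s'}=e^{\de\ell A^T}F_s+O(m(Q))$ across a cell with two stations. For a cell with one station, $F_s=O(m(Q))$.

Here, and only here, we use that $A$ has no eigenvalue on the imaginary axis. Split $F=F^++F^-$ into its components in the expanding and contracting subspaces of $A^T$. In adapted norms, the function $\Psi(F)=\|F^+\|-\|F^-\|$ satisfies
\[
\Psi(F_{s'})-\Psi(F_s)\ge C^{-1}\de|F_s|-Cm(Q),
\]
where $C$ depends only on $A$. Summing over the cells of $W$ gives
\[
\de\sum_s|F_s|\le C\Big(m(W)+\sum_{\rm ends}|F_s|\Big).
\]
Also $\sum_Qm^*(Q)\le3m(W)+\sum_{\rm ends}m_s$. Now sum Lemma~\ref{step} over the cells and take $\eta$ small.
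\end{proof}

{\bf We now fix $L$.} The {\it band} of height $\ve$ over a station $s$ is the part of the cell above $s$ lying within height $\ve$ of $D_s$. For $\ve<1/10$, put
\[
\gamma_s=\frac1\ve\int_{\text{band of height }\ve}\la V,\partial_t\ra,\qquad\beta_s=|\mu_s+\gamma_s|+|F_s|+m_s .
\]
These numbers are bounded independently of $\ve$. Call $s$ {\it quiet} if $\beta_s\le\ve^{1/4}$. Let $B_s$ be the closed band of height $1/10$.

\begin{lemma}\label{quiet}
For every small $\ve$ there is $\ve'\in(0,1)$ such that $s$ is quiet whenever $\de\le\ve'$ and $\cD(B_s)+m_s\le\ve'$.
\end{lemma}

\begin{proof}
Let $\de$ and $\cD(B_s)+m_s$ tend to zero. By Lemma~\ref{O}(2), the sides of the bands subconverge in $C^1$ to a surface in $\R^3$. It has mean curvature $1$, and its slices are $C^1$-close to circles.

The area of the free boundary in $B_s$ tends to zero. So, apart from a family whose measure tends to zero, the horizontal chords of the band are chords of $\Omega$. By Lemma~\ref{chord}(2), the normals at the two ends of each horizontal chord of the limit are mirror images. Hence each slice is a circle, along which $n=\la\nu,\partial_t\ra$ is constant.

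It follows that $F_s\to0$ and $\mu_s\to-2\pi r^2n$. Also $\la V,\partial_t\ra\to2n$ in measure, so $\gamma_s$ tends to the average of $2\pi r^2n$ over an interval of heights of length $\ve$. By the $C^{1,1/2}$ bound, $\limsup\beta_s\le C\sqrt\ve<\ve^{1/4}$.
\end{proof}

\section{The proof of Theorem~\ref{main}.}\label{s7}

We treat both cases together, with $L$ fixed and large. In Case (A) there are no stations, and sums over ends are empty. Constants $C$ are independent of $\Sigma$, $\ve$ and $\de$, and we assume $\de L\le1$.

Choose a maximal family of disjoint balls $B(x,L)$ centered at bad points, and let $b$ be their number. The $3L$-neighborhood of the bad set has volume at most $CL^3b$.

Let $W_0$ be the union of the cells that contain a point at distance greater than $2L$ from the bad set. It is disjoint from the chosen balls and has at most $CL^3b$ ends. Every point of $\Omega-W_0$ lies within $2L$ of the bad set, or in a component of $\Omega-O$ near the contact set.

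\medskip\noindent{\bf Step 1: the main inequality.} Let $W$ be obtained from $W_0$ by deleting $k$ cells, one at a time, at the ends of its chains. Then $W$ also has at most $CL^3b$ ends.

Let $\chi$ be $0$ on $W$ and $1$ on $\Omega-W$, except on the band of height $\ve$ over each end, where we interpolate linearly in $t$. The quantities $\cT_W(S)$ and $\cV(W)$ differ only by the integral over the free boundary of $W$. The area of that boundary is $m(W)/(2\Lambda-2)$. Apart from an area $O(\ve)$ at each end, it is also the set across which $\chi$ jumps.

Apply \eqref{id} to Lipschitz approximations of $\chi$. Estimate $\int(1-\chi)\,d\cV$ by \eqref{cellA} or \eqref{cellB}. Adding the results and using \eqref{mink} and \eqref{Lam}, we obtain
\begin{equation}\label{pre}
\tfrac34c_1m(W)+\int\chi\,d\cD\le\sum_{\rm ends}\beta_s+C\ve L^3b+C\de\big(\Vol(\Omega-W)+L^3b\big).
\end{equation}

We next bound the volume. The same estimate gives $\int\chi\,d\cV=-\int(1-\chi)\,d\cV\le CL^3b$. By the definition of $\cV$,
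\[
\Area(\Sigma-W)\le C\big(\Vol(\Omega-W)+L^3b\big).
\]
The components of $\Omega-O$ near the contact set meet the orbits of any field of $\mathfrak k$ in segments of length $o(1)$. So their volume is at most $o(1)$ times their boundary area. As $L$ is large, the term $o(1)\Area(\Sigma-W)$ can be absorbed, and
\[
\Vol(\Omega-W)\le C(L^3b+k)+m(W).
\]
For small $\de$, \eqref{pre} becomes
\begin{equation}\label{master}
\tfrac12c_1m(W)+\int\chi\,d\cD\le\sum_{\rm ends}\beta_s+C\ve L^3b+C\de(L^3b+k).
\end{equation}
By the definition of bad points, $\int\chi\,d\cD\ge b/L$.

\medskip\noindent{\bf Step 2: there are no bad points.} In Case (A), take $W=W_0$ and $\ve=0$. Then $b/L\le C\de L^3b$, so $b=0$ for small $\de$.

In Case (B), taking $W=W_0$ in \eqref{master} first gives $m(W_0)\le CL^3b$. Now delete cells from each end of $W_0$ until a quiet station is reached or the chain is exhausted, and let $W$ be what remains.

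Every station passed in this process satisfies $\cD(B_s)+m_s>\ve'$, by Lemma~\ref{quiet}. The corresponding bands $B_s$ are disjoint, and $\chi=1$ on them. Hence
\[
k\le\frac C{\ve'}\Big(L^3b+\int\chi\,d\cD\Big).
\]
All ends of $W$ are quiet, so \eqref{master} gives
\[
\Big(1-\frac{C\de}{\ve'}\Big)\int\chi\,d\cD\le C\Big(\ve^{1/4}+\frac\de{\ve'}\Big)L^3b .
\]
Choose $\ve$ small in terms of $L$, and then $\de$ small in terms of $\ve'$ and $L$. Since $\int\chi\,d\cD\ge b/L$, we conclude that $b=0$.

\medskip\noindent{\bf Step 3: $\Sigma$ is a sphere.} Now $W_0$ is the union of all the cells, and \eqref{master} gives $m=0$.

In Case (A), no cell has free boundary. The boundary of a cell is then a sphere contained in $\Sigma$, so it equals $\Sigma$.

In Case (B), there are no lateral components. A highest cell is the upper half of a ball, approximated by a component $O_1$ of $O$. By \eqref{bal}, its station has $f_s=0$. Apply the first variation formula with $Y=K^v$ to each half of $O_1$. It gives $\int\la K^v,\nu\ra\,d\bar m=0$ on each half. The free boundary of that half lies near its pole, where $\la K^v,\nu\ra$ has a strict sign. So $O_1$ has no free boundary, and $\Sigma=\partial O_1$ is a sphere.

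The upper bound required on $\de=1/H$ depends only on $X$ and, in Case (A), on the constants of $Z$. By Lemma~\ref{exp}, both items of Theorem~\ref{main} follow. \qed

\end{document}
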